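\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{Short switchings and the Alon--Kim Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1997 Alon and Kim conjectured that a $k$-uniform hypergraph of maximum degree $D$, in which any two edges share at most $t$ vertices, has chromatic index at most $(t-1+1/t+o(1))D$. The case $t=1$ is the Pippenger--Spencer Theorem, and the case $k=t=2$ follows from Shannon's Theorem. Alon and Kim proved their conjecture for intersecting hypergraphs.

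We prove the conjecture for all $k$ and $t$. We also show that $(k-1+o(1))D$ colours suffice for every $k$-partite $k$-uniform hypergraph. In particular, a coloured bipartite multigraph whose degrees and colour classes have size at most $D$ splits into $(2+o(1))D$ rainbow matchings.

Both proofs rest on random matchings which are built using only switchings of bounded length, so that distant parts of the matching are independent.
\end{abstract}

\section{Introduction}
A hypergraph consists of a finite set of vertices and a finite family of non-empty sets of vertices, called edges. We allow repeated edges. A hypergraph is \emph{$k$-uniform} if all its edges have size $k$, and \emph{$k$-bounded} if they all have size at most $k$. Its \emph{chromatic index} $\chi'(H)$ is the least number of matchings into which its edges can be partitioned. Many decomposition problems ask for a chromatic index. For instance, splitting a Latin square into partial transversals, or a coloured graph into rainbow matchings, amounts to colouring the edges of a $3$-uniform hypergraph.

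A $k$-bounded hypergraph of maximum degree $D$ needs at least $D$ colours, and greedy colouring uses at most $kD$. Where the truth lies depends on how the edges overlap. For multigraphs, Shannon \cite{Shannon} showed that $3D/2$ colours are enough. For larger $k$ the central result concerns hypergraphs with small codegrees, where the \emph{codegree} of a set of vertices is the number of edges containing it.

\begin{theorem}[Pippenger and Spencer, \cite{PS}; see also Kahn, \cite{Kahn}]\label{PStheorem}
For all $k$ and $\eta>0$ there are $\delta>0$ and $D_0$ such that the following holds for $D\geq D_0$. If $H$ is a $k$-bounded hypergraph with maximum degree at most $D$ in which every pair of vertices has codegree at most $\delta D$, then $\chi'(H)\leq(1+\eta)D$.
\end{theorem}
This is often stated for uniform hypergraphs without repeated edges. The form above follows by padding each edge to size $k+1$ with new vertices of degree one.

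Call a hypergraph \emph{$t$-simple} if any two of its edges share at most $t$ vertices. Alon and Kim proposed a common generalisation of Shannon's bound and of the $1$-simple case of Theorem~\ref{PStheorem}.

\begin{conjecture}[Alon and Kim, \cite{AK}]\label{AKconj}
For all $k\geq t\geq 1$ and $\epsilon>0$ there is a $D_0$ such that every $k$-uniform $t$-simple hypergraph with maximum degree at most $D$, where $D\geq D_0$, has chromatic index at most $(t-1+1/t+\epsilon)D$.
\end{conjecture}
The constant cannot be lowered when there is a projective plane of order $t-1$. Indeed, repeat each line $D/t$ times and pad the copies with vertices of degree one. This gives $(t-1+1/t)D$ pairwise intersecting edges.

Alon and Kim proved the conjecture for intersecting hypergraphs. When $t=k$ its fractional relaxation follows from a theorem of F\"uredi, Kahn and Seymour \cite{FKS}, which extends work of F\"uredi \cite{Furedi}. Chan and Lau \cite{CL} gave an algorithmic proof of that bound, and obtained the constant $k-1$ for $k$-partite hypergraphs. To our knowledge the conjecture itself was open for every pair $(k,t)$ with $t\geq2$ and $k\geq3$; see the survey \cite{Survey}.

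A natural way to pass from a fractional colouring to an integral one is to sample matchings and apply a concentration inequality. The union bound then requires $D$ to be large compared with the logarithm of the number of vertices. A restriction of this kind appears, for example, in recent work on colouring the intersection of two matroids \cite{Arndt}. Conjecture~\ref{AKconj} allows no such assumption.

Our main theorem proves Conjecture~\ref{AKconj}, under a weaker hypothesis than $t$-simplicity.

\begin{theorem}\label{MainTheorem}
For all $k\geq t\geq1$ and $\epsilon>0$ there are $\delta>0$ and $D_0$ such that the following holds for $D\geq D_0$. Let $H$ be a $k$-bounded hypergraph with maximum degree at most $D$ in which every set of $t+1$ vertices has codegree at most $\delta D$. Then
$$\chi'(H)\leq\left(t-1+\frac1t+\epsilon\right)D.$$
\end{theorem}

A hypergraph is \emph{$k$-partite} if its vertices can be split into $k$ classes so that no edge has two vertices in one class. For such hypergraphs the case $t=k$ can be improved.

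\begin{theorem}\label{PartiteTheorem}
For all $k\geq2$ and $\epsilon>0$ there is a $D_0$ such that every $k$-partite hypergraph with maximum degree at most $D$, where $D\geq D_0$, has chromatic index at most $(k-1+\epsilon)D$.
\end{theorem}
This constant is best possible when there is a projective plane of order $k-1$: delete one point and the lines through it, and repeat the other lines $D/(k-1)$ times. For $k=3$ the theorem says that a bipartite multigraph of maximum degree at most $D$, coloured so that no colour is used more than $D$ times, splits into at most $(2+\epsilon)D$ rainbow matchings.

Our argument has a loose parallel in Pokrovskiy's work on rainbow matchings and rainbow connectedness \cite{Pok}. The idea there is that an $\epsilon$-fraction of slack lets one work with switchings of bounded length only. These are organised by an auxiliary graph recording robust, short connections, and a flexible structure is enlarged a bounded number of times while its constants deteriorate. We use none of the lemmas of \cite{Pok}, but two of our steps resemble this idea. First, we repeatedly enlarge an auxiliary graph on $V(H)$ until it cuts each edge into \emph{blocks}, with different blocks of an edge having neither a short connection nor large codegree. Second, we find matchings of blocks using only short fractional switchings. Such matchings have the following property.

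\begin{definition}\label{LocalDef}
The distance between two edges of a hypergraph is their distance in the line graph. A random set $M$ of edges is \emph{$R$-local} if there are independent random variables, one for each edge and called labels, such that each event $e\in M$ is determined by the labels of the edges within distance $R$ of $e$.
\end{definition}
Locality makes the different blocks of an edge behave independently. It also lets the Local Lemma replace the union bound, which removes the dependence on the number of vertices.

Several other ingredients have precedents. Blocks and random matchings of bounded dependence were used by Chakraborti, Christoph, Hunter, Montgomery and Petrov \cite{CCHMP} to find large transversals in equi-$n$-squares. The random walk in Lemma~\ref{WalkLemma} is a bounded-range relative of the walks used in discrepancy theory \cite{Bansal,LM}. The peeling in Lemma~\ref{PeelLemma} is an approximate form of the ordering of Chan and Lau \cite{CL}, and colouring greedily along such an ordering is akin to the iterated packing of Parekh and Pritchard \cite{PP}. Lemma~\ref{EveryEdgeLemma} uses the shifting technique of Baker \cite{Baker}.

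Section~\ref{SectionLocal} constructs local matchings in hypergraphs of bounded degree. Sections~\ref{SectionMain} and~\ref{SectionPartite} contain the proofs of Theorems~\ref{MainTheorem} and~\ref{PartiteTheorem}, and Section~\ref{SectionConclusion} lists some questions which remain open. Apart from Theorem~\ref{PStheorem}, we use only Brouwer's Fixed Point Theorem and standard probabilistic tools \cite{AS}.

\section{Switchings and local matchings}\label{SectionLocal}
Throughout this section $\cB$ is a $t$-bounded hypergraph of maximum degree at most $B$, and
$$c=t-1+1/t\geq1,\qquad \Lambda=tB.$$
We identify hypergraphs with their edge sets. Every edge of $\cB$ meets at most $\Lambda$ edges, counting itself. A \emph{component} of $W\subseteq\cB$ is a component of the line graph of $W$. We write $(a)_+=\max(a,0)$.

For $F\subseteq\cB$, let $A_F$ be the incidence matrix with rows indexed by the vertices and columns indexed by $F$, and let $\nu(F)=\dim\ker A_F$. We will use two immediate facts. If $F'\subseteq F$ then $\nu(F')\leq\nu(F)$. Also, $F$ covers at least $|F|-\nu(F)$ vertices. The \emph{load} of a vertex under a weighting of the edges is the total weight of the edges containing it. A \emph{fractional matching} is a non-negative weighting with all loads at most $1$.

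Our goal is to turn a fractional matching $x$ into local random matchings which contain each edge $e$ with probability about $x_e/c$ or more. We begin by making $x$ sparse. One would normally do this by moving along vectors in the kernel of the incidence matrix, but such vectors may have very large support. We use the following substitutes.

\begin{definition}
For $F\subseteq\cB$ let $P_F=(I-A_F^TA_F/\Lambda)^\ell$. The column of $P_F$ indexed by $e\in F$ is the \emph{switching of length $\ell$} at $e$ in $F$.
\end{definition}
Informally, a switching puts weight on $e$ and then makes $\ell$ attempts to restore the loads by adjusting neighbouring edges. The entries of $A_F^TA_F$ are the numbers $|e\cap f|$, so its row sums are at most $\Lambda$ and its eigenvalues lie in $[0,\Lambda]$. It follows that the absolute row sums of $P_F$ are at most $2^\ell$. Row $e$ of $P_F$ is supported within distance $\ell$ of $e$, and depends only on the part of $F$ within that distance.

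Given $0<\theta\leq1$, set
$$a=(t+1)/\theta,\qquad \ell=\lceil a\Lambda/\theta\rceil,\qquad T=\lceil a4^\ell/\theta^2\rceil,\qquad \sigma=\sqrt{a/T}\leq\theta2^{-\ell}.$$
Let $x$ be a fractional matching of $W\subseteq\cB$. The \emph{$\theta$-walk} on $W$ starts at $y^0=x$. Given $y^j$, let $F_j=\{e\in W:y^j_e\geq\theta\}$, let $\xi^j$ be a vector of fresh independent uniform signs on $F_j$, and put
$$y^{j+1}=y^j+\sigma P_{F_j}\xi^j,$$
leaving the coordinates outside $F_j$ unchanged. The output is $y=y^T$. The next lemma shows that the walk nearly exhausts the kernel while hardly changing the loads.

\begin{lemma}\label{WalkLemma}
Let $m=|W|$ and $F=\{e\in W:y_e\geq\theta\}$. Then $y\geq0$, $\E y=x$, and
$$\E\|A_W(y-x)\|^2\leq\theta m,\qquad \E\|y\|^2\leq(t+1)m,\qquad \E\nu(F)\leq\theta m.$$
\end{lemma}
\begin{proof}
A step changes only coordinates which are at least $\theta$, and changes them by at most $\sigma2^\ell\leq\theta$. Hence $y\geq0$ and $F_0\supseteq F_1\supseteq\dots\supseteq F_T=F$. The sequence $(y^j)$ is a martingale, so $\E y=x$ and its increments are orthogonal.

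Condition on $y^j$, and let $\lambda$ run over the eigenvalues of $A_{F_j}^TA_{F_j}$ with multiplicity. Then
\begin{align*}
\E\|P_{F_j}\xi^j\|^2&=\sum_\lambda(1-\lambda/\Lambda)^{2\ell}\geq\nu(F_j),\\
\E\|A_{F_j}P_{F_j}\xi^j\|^2&=\sum_\lambda\lambda(1-\lambda/\Lambda)^{2\ell}\leq\frac{m\Lambda}{2\ell}.
\end{align*}
Summing the second estimate over $j$ gives $\E\|A_W(y-x)\|^2\leq am\Lambda/(2\ell)\leq\theta m$.

Since $y\geq0$ and edges are non-empty, we have $\|y\|^2\leq\|A_Wy\|^2$. Since $W$ covers at most $tm$ vertices, we have $\|A_Wx\|^2\leq tm$. Therefore $\E\|y\|^2\leq tm+\theta m\leq(t+1)m$. Finally, summing the first estimate gives
$$(t+1)m\geq\E\|y\|^2\geq\sigma^2\sum_{j=0}^{T-1}\E\nu(F_j)\geq a\,\E\nu(F).\qedhere$$
\end{proof}

Next we take a sparse fractional matching apart. Let $z$ be a fractional matching of $S\subseteq\cB$. An edge $e\in S'\subseteq S$ is \emph{removable from $S'$} if
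$$\sum_{f\in S':\,f\cap e\neq\emptyset}z_f\leq c,$$
where the sum includes $f=e$. A \emph{round of peeling} deletes all removable edges from the current set simultaneously. The following lemma is the only place where the value of $c$ matters.

\begin{lemma}\label{PeelLemma}
Let $\gamma>0$ and $K=\lceil t(t+1)/\gamma\rceil$. After $K$ rounds of peeling, at most $\gamma|S|+(t+1)\nu(S)$ edges of $S$ remain.
\end{lemma}
\begin{proof}
Call a vertex \emph{light} if its degree in the current set is between $1$ and $t$. Let $e$ be an edge of largest weight at a light vertex $v$. The edges at $v$ have total weight at most $\min(tz_e,1)$, and each other vertex of $e$ contributes at most $1-z_e$ more. We have
$$\min(tz_e,1)+(t-1)(1-z_e)\leq t-1+1/t,$$
since the left side is largest at $z_e=1/t$. So every light vertex lies in a removable edge.

In one of the $K$ rounds at most $|S|/K$ edges are peeled. Let $S'$ be the set at the start of that round. It has $u\leq t|S|/K$ light vertices, and it covers at least $|S'|-\nu(S)$ vertices. Counting incidences gives
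$$t|S'|\geq(t+1)\big(|S'|-\nu(S)-u\big).$$
Hence $|S'|\leq(t+1)(\nu(S)+u)\leq(t+1)\nu(S)+\gamma|S|$.
\end{proof}

Together these lemmas give a local matching which is good on average. We will need to run the construction on a random subhypergraph, so we define it for all subhypergraphs at once.

\begin{lemma}\label{AverageLemma}
For all $t,B$ and $\eta>0$ there is an $R$ such that the following holds. Let $x$ be a fractional matching of $\cB$. There are independent labels on the edges of $\cB$ and, for each $W\subseteq\cB$, a random matching $M(W)\subseteq W$ with these properties.
\begin{enumerate}[(i)]
\item Whether $e\in M(W)$ is determined by the labels of the edges within distance $R$ of $e$, together with which of those edges lie in $W$.
\item Every component $C$ of $W$ satisfies $\sum_{e\in C}\big(x_e/c-\Prob(e\in M(W))\big)_+\leq\eta|C|$.
\end{enumerate}
\end{lemma}
\begin{proof}
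Choose $0<\gamma<1$ with $3\gamma+\sqrt{4\gamma(t+1)}\leq\eta$. We use Lemma~\ref{PeelLemma} only in the following weak form: there are constants $K$ and $K'$, depending only on $t,B,\gamma$, such that
\begin{equation}\label{PeelBound}
\E\big(\text{number of edges of $S$ not peeled in $K$ rounds}\big)\leq3\gamma|S|+K'\nu(S).
\end{equation}
Choose $\theta>0$ with $(B/\gamma^2+K')\theta\leq\gamma$, and let $Q=\lceil1/\gamma\rceil$. Fix a proper edge-colouring $\phi$ of $\cB$ with $\Lambda$ colours. The label of an edge consists of $T$ independent signs and an independent uniformly random ordering of $[Q]$. We construct $M(W)$ in three steps.
\begin{itemize}
\item Run the $\theta$-walk on $W$ from the restriction of $x$, using the signs in the labels. Let $y$ be its output and let $F=\{e\in W:y_e\geq\theta\}$.
\item Let $S$ consist of the edges of $F$ all of whose vertices have load at most $1+\gamma$ under $y$. Then $z=y/(1+\gamma)$ is a fractional matching of $S$. Perform $K$ rounds of peeling, and let $S^*$ be the set of peeled edges.
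\item Go through $S^*$ from the last round to the first, and within a round in order of $\phi$. Give each edge $e$ the first $\lfloor Qz_e/c\rfloor$ numbers in its ordering of $[Q]$ which have not been given to an edge meeting $e$. Let $M(W)$ be the set of edges which receive the number $1$.
\end{itemize}
In the third step, every edge treated before $e$ was still present in the round when $e$ was peeled. Thus $e$ and its previously treated neighbours need at most $Q$ numbers in total, and the step can be carried out. Clearly $M(W)$ is a matching.

The value $y_e$ is determined within distance $\ell T$ of $e$. Whether and when $e$ is peeled is determined within distance $\ell T+1+K$. The third step has at most $K\Lambda$ stages, each treating pairwise disjoint edges. So (i) holds with $R=\ell T+1+K+K\Lambda$.

All three steps act separately on the components of $W$. To prove (ii) we may therefore assume that $W=C$. Let $m=|C|$. By Lemma~\ref{WalkLemma}, the expected number of vertices with load above $1+\gamma$ is at most $\theta m/\gamma^2$. Using (\ref{PeelBound}) and $\nu(S)\leq\nu(F)$, we get
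$$\E|F\setminus S^*|\leq B\theta m/\gamma^2+3\gamma m+K'\theta m\leq4\gamma m.$$
Edges outside $F$ have weight less than $\theta\leq\gamma$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{LostWeight}
\E\sum_{e\notin S^*}y_e\leq\gamma m+\big(\E\|y\|^2\cdot\E|F\setminus S^*|\big)^{1/2}\leq\big(\gamma+\sqrt{4\gamma(t+1)}\big)m.
\end{equation}
The third step is symmetric under permutations of $[Q]$. Conditional on the first two steps, an edge $e\in S^*$ thus lies in $M(W)$ with probability $\lfloor Qz_e/c\rfloor/Q\geq z_e/c-\gamma$. Since $\E y_e=x_e\leq1$ and $c\geq1$, it follows that
$$x_e/c-\Prob(e\in M(W))\leq2\gamma+\E\big(y_e\mathbf 1_{e\notin S^*}\big).$$
The right side is non-negative. Summing over $e$ and applying (\ref{LostWeight}) proves (ii).
\end{proof}

A guarantee on average is not enough for colouring, because the exceptional edges could all lie in one place. The main lemma of this section gives a guarantee for every edge. We assign heights to the edges, let high edges take priority over low ones, and choose the heights by a fixed point argument.

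\begin{lemma}\label{EveryEdgeLemma}
For all $t,B$ and $\eta>0$ there are $R$ and $q$ such that the following holds. For every fractional matching $x$ of $\cB$ there are $R$-local random matchings $M_1,\dots,M_q$ such that every edge $e$ satisfies
$$\frac1q\sum_{s=1}^q\big(x_e/c-\Prob(e\in M_s)\big)_+\leq\eta.$$
\end{lemma}
\begin{proof}
We may assume that $\eta\leq1$. Set $\mu=8\Lambda/\eta$ and $q=\lceil16/\eta\rceil$. Apply Lemma~\ref{AverageLemma} with $\eta'=\eta\mu^{-(q+1)}/8$ in place of $\eta$, obtaining a radius $R'$ and matchings $M(W)$. Let $R=R'+1$.

Add to the label of each edge $e$ an independent uniform variable $U_e\in[0,1)$. Given a vector $h\in\mathbb R^{\cB}$ of heights, put $g_e=\lfloor h_e+U_e\rfloor$. For $s\in[q]$, the \emph{$s$-level} of $e$ is $\lfloor(g_e+s)/q\rfloor$. Let $W_s$ be the set of edges which meet no edge of higher $s$-level, and let $M_s=M(W_s)$. For each fixed $h$ this matching is $R$-local, by Lemma~\ref{AverageLemma}(i). Define
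$$L_e(h)=\frac1q\sum_{s=1}^q\big(x_e/c-\Prob(e\in M_s)\big)_+.$$
The distribution of $g$ depends continuously on $h$, and so $L_e$ is continuous.

\begin{claim}\label{WeightedClaim}
For every $h$, the weights $w_e=\mu^{h_e}$ satisfy $\sum_ew_eL_e(h)\leq\frac{3\eta}8\sum_ew_e$.
\end{claim}
\begin{proof}
By convexity of $(\cdot)_+$, it suffices to prove the bound with all probabilities conditioned on an arbitrary value of $g$. This fixes the sets $W_s$.

Call $e$ \emph{low} if it meets an edge $f$ with $h_f>h_e+1$. In that case $w_e<w_f/\mu$, so the low edges have total weight at most $(\Lambda/\mu)\sum_fw_f$. If $e$ is not low, then $g_f\leq g_e+2$ for every $f$ meeting $e$, and so $e\notin W_s$ for at most two values of $s$. Every term $(\cdot)_+$ is at most $1$. Hence the pairs $(e,s)$ with $e\notin W_s$ contribute at most $(\Lambda/\mu+2/q)\sum_ew_e\leq\frac\eta4\sum_ew_e$.

Intersecting edges of $W_s$ have the same $s$-level. Within a component $C$ of $W_s$, therefore, heights differ by at most $q+1$. Lemma~\ref{AverageLemma}(ii) gives
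$$\sum_{e\in C}w_e\big(x_e/c-\Prob(e\in M(W_s))\big)_+\leq\eta'|C|\max_{e\in C}w_e\leq\frac\eta8\sum_{e\in C}w_e.$$
Summing over components and averaging over $s$ proves the claim.
\end{proof}

Choose $h^*>0$ with $\mu^{h^*}\geq2|\cB|$. Consider the continuous map from $[0,h^*]^{\cB}$ to itself which replaces each $h_e$ by the point of $[0,h^*]$ nearest to $h_e+L_e(h)-\eta$. By Brouwer's Theorem it has a fixed point $h$. There, $L_e(h)>\eta$ implies $h_e=h^*$, and $L_e(h)<\eta$ implies $h_e=0$.

Suppose that $L_f(h)>\eta$ for some $f$. Then $\sum_ew_e\geq\mu^{h^*}\geq2|\cB|$. The edges with $L_e(h)<\eta$ all have weight $1$, so
$$\sum_ew_eL_e(h)\geq\eta\Big(\sum_ew_e-|\cB|\Big)\geq\frac\eta2\sum_ew_e.$$
This contradicts Claim~\ref{WeightedClaim}. Thus $L_e(h)\leq\eta$ for every $e$.
\end{proof}
Although $h^*$ depends on the size of $\cB$, the constants $R$ and $q$ do not.

\section{Proof of Theorem~\ref{MainTheorem}}\label{SectionMain}
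We continue to write $c=t-1+1/t$. We use the Local Lemma in the following form. Suppose that finitely many events are determined by independent variables, that each has probability at most $p$, and that each shares variables with at most $d$ others. If $3p(d+1)\leq1$, then with positive probability none of them occurs.

We first record a routine way of rounding a fractional partition of the edges.

\begin{lemma}\label{SplitLemma}
Let $D$ be sufficiently large in terms of $k$, and let $H$ be $k$-bounded with maximum degree at most $D$. Suppose that each edge $e$ has a probability distribution $\pi_e$ on a set $I$ with $|I|\leq D$. Then $H$ can be partitioned into hypergraphs $H_i$, $i\in I$, such that $\pi_e(i)>0$ whenever $e\in H_i$, and every set $U$ of one or two vertices lies in at most $\sum_{e\supseteq U}\pi_e(i)+D^{2/3}$ edges of $H_i$.
\end{lemma}
\begin{proof}
Place each edge $e$ independently according to $\pi_e$. By Hoeffding's inequality, the bound fails for a given pair $(U,i)$ with probability at most $\exp(-2D^{1/3})$. This event involves at most $D$ edges, and each edge is involved in at most $k^2D$ events. The Local Lemma applies.
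\end{proof}

The next definition describes the hypergraphs to which local matchings can be applied directly.

\begin{definition}
Let $G$ be a graph on $V(H)$. The \emph{blocks} of an edge $e\in H$ are the vertex sets of the components of $G[e]$. We say that $H$ is \emph{$(r,d)$-separated} by $G$ if any two vertices lying in different blocks of some edge have distance more than $r$ in $G$ and codegree at most $d$ in $H$.
\end{definition}

The following lemma is the heart of the proof. We sample many matchings of blocks and assign each edge to a matching which contains all of its blocks. The edges assigned to one matching are then coloured by Theorem~\ref{PStheorem}.

\begin{lemma}\label{SeparatedLemma}
For all $k\geq t\geq1$, $\Delta\geq0$ and $\epsilon>0$ there are $r\geq1$, $\delta>0$ and $D_0$ such that the following holds for $D\geq D_0$. Let $H$ be $k$-bounded with maximum degree at most $D$, and suppose that every set of $t+1$ vertices has codegree at most $\delta D$. If $H$ is $(r,\delta D)$-separated by a graph $G$ of maximum degree at most $\Delta$, then $\chi'(H)\leq(c+\epsilon)D$.
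\end{lemma}
\begin{proof}
Choose $\eta>0$ with $(k+3)\eta\leq1/2$ and
\begin{equation}\label{EtaChoice}
\frac{(1+\eta)(c+\eta)}{1-(k+3)\eta}<c+\epsilon.
\end{equation}
Set $B=2^{(\Delta+1)^k}$, $\rho=\eta/(kB)$ and $p_0=(\rho/2)^k$. Let $R$ and $q$ be given by Lemma~\ref{EveryEdgeLemma} for $t$, $B$ and $\eta\rho$. Put
$$r=(2R+3)k,\qquad J=k(kB+1)^{2R+2}.$$
Choose $0<\delta\leq\rho$ so small that $J\delta/(p_0\eta\rho)^2\leq\eta p_0/k$, and so that Theorem~\ref{PStheorem} holds for $k$ and $\eta$ with codegree parameter $3\delta/p_0$. Finally, let $D$ be large in terms of all these constants.

Let $\cB$ be the hypergraph, without repeated edges, formed by all blocks of edges of $H$. A block containing $v$ lies within distance $k-1$ of $v$ in $G$, so $\cB$ has maximum degree at most $B$. Let $x_bD$ be the number of edges of $H$ having $b$ as a block. Each edge through $v$ has exactly one block containing $v$, so $x$ is a fractional matching of $\cB$. If $|b|>t$, then $x_b\leq\delta\leq\rho$.

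Apply Lemma~\ref{EveryEdgeLemma} to the blocks of size at most $t$, obtaining $M_1,\dots,M_q$. Say that $s$ is \emph{bad} for $b\in\cB$ if $\Prob(b\in M_s)<x_b/c-\rho$. At most $\eta q$ values of $s$ are bad for a block of size at most $t$, and none is bad for a larger block. Say that $s$ is \emph{good} for $e\in H$ if it is bad for no block of $e$. At least $(1-k\eta)q$ values are good for each edge.

We modify $M_s$ so that every block has some chance of appearing. Independently mark each block with probability $\rho$. Let $M'_s$ consist of the marked blocks which meet no other marked block, together with the unmarked blocks of $M_s$ which meet no marked block. This is an $(R+1)$-local matching of $\cB$. A block meets at most $kB$ blocks, counting itself, so
$$p_s(b):=\Prob(b\in M'_s)\geq(1-\eta)\big(\rho+\Prob(b\in M_s)\big).$$
In particular $p_s(b)\geq\rho/2$ always, and
\begin{equation}\label{BlockProb}
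p_s(b)\geq(1-\eta)\max(\rho,x_b/c)\quad\text{if $s$ is not bad for $b$.}
\end{equation}

If two blocks are within distance $2R+2$ in $\cB$, then their vertices are within distance $r$ in $G$. By separation, different blocks of an edge $e$ are further apart than this, and so the events that they lie in $M'_s$ are mutually independent. The probability that they all lie in $M'_s$ is therefore
$$p_s(e):=\prod_{b\text{ a block of }e}p_s(b)\geq p_0.$$
For a block $b$ of $e$, define
$$Y_{e,b}=\prod_{\substack{b'\text{ a block of }e\\ b'\neq b}}\frac{\mathbf 1_{b'\in M'_s}}{p_s(b')},\qquad X_b=\sum_{e:\,b\text{ is a block of }e}Y_{e,b}.$$
Call $b$ \emph{overloaded} if $X_b>(x_b+\eta\rho)D$.

\begin{claim}\label{OverloadClaim}
For every $s$, each block is overloaded with probability at most $\eta p_0/k$.
\end{claim}
\begin{proof}
We have $\E Y_{e,b}=1$ and $0\leq Y_{e,b}\leq1/p_0$, so $\E X_b=x_bD$. The variables $Y_{e,b}$ and $Y_{f,b}$ are independent unless some block $b''\neq b$ of $f$ is within distance $2R+2$ of a block of $e$. Given $e$, there are at most $J$ possibilities for $b''$. By separation, at most $\delta D$ edges $f$ have both $b$ and $b''$ as blocks. Hence $\operatorname{Var}X_b\leq J\delta D^2/p_0^2$. The claim follows from Chebyshev's inequality and the choice of $\delta$.
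\end{proof}

Let $n=\lceil D^{1/4}\rceil$ and $N=qn$. For each $(s,j)\in[q]\times[n]$, take an independent copy $M'_{s,j}$ of $M'_s$. Say that $(s,j)$ \emph{admits} $e\in H$ if $s$ is good for $e$, all blocks of $e$ lie in $M'_{s,j}$, and none of them is overloaded in this copy.

\begin{claim}\label{AdmitClaim}
The copies can be chosen so that, whenever $s$ is good for $e$, at least $(1-2\eta)p_s(e)n$ of the pairs $(s,j)$ admit $e$.
\end{claim}
\begin{proof}
By Claim~\ref{OverloadClaim}, each of these $n$ pairs admits $e$ with probability at least $p_s(e)-\eta p_0\geq(1-\eta)p_s(e)$, independently of the others. By Hoeffding's inequality, the conclusion fails for $(e,s)$ with probability at most $\exp(-2\eta^2p_0^2n)$.

Regard all the labels and marks of one block, in all copies, as a single variable. The failure event for $(e,s)$ involves only blocks within distance $R+1$ of a block of an edge meeting $e$. So each event involves $O(D)$ variables and each variable is involved in $O(D^2)$ events, where the implied constants do not depend on $D$ or $H$. Since $n\geq D^{1/4}$, the Local Lemma applies.
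\end{proof}

Fix such copies. For $e\in H$, let $Z_e$ be the sum of $1/p_s(e)$ over all pairs $(s,j)$ admitting $e$. By Claim~\ref{AdmitClaim},
$$Z_e\geq(1-k\eta)(1-2\eta)qn\geq\big(1-(k+2)\eta\big)N\geq N/2.$$
Define $\pi_e(s,j)=1/(p_s(e)Z_e)$ if $(s,j)$ admits $e$, and $\pi_e(s,j)=0$ otherwise. This is a probability distribution, and all its values are at most $2/(p_0N)$.

Consider a pair $(s,j)$ and a vertex $v$ lying in some admitted edge. As $M'_{s,j}$ is a matching, all admitted edges through $v$ have the same block $b\ni v$. This block is not overloaded, and $s$ is not bad for it. Each such edge has $1/p_s(e)=Y_{e,b}/p_s(b)$. Using (\ref{BlockProb}), we obtain
$$\sum_{e\ni v}\pi_e(s,j)\leq\frac{(x_b+\eta\rho)D}{p_s(b)\big(1-(k+2)\eta\big)N}\leq\frac{(c+\eta)D}{\big(1-(k+3)\eta\big)N}.$$
If $u$ and $v$ lie in different blocks of $M'_{s,j}$, then they lie in different blocks of any admitted edge containing both. Separation then gives $\sum_{e\supseteq\{u,v\}}\pi_e(s,j)\leq2\delta D/(p_0N)$.

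Apply Lemma~\ref{SplitLemma} to partition $H$ into hypergraphs $H_{s,j}$. Every edge of $H_{s,j}$ is a union of blocks of $M'_{s,j}$. Contract each of these blocks to a vertex, which does not change which edges intersect. The resulting hypergraph is $k$-bounded and has maximum degree at most
$$D':=\frac{(c+\eta)D}{\big(1-(k+3)\eta\big)N}+D^{2/3}.$$
Its pairs have codegree at most $2\delta D/(p_0N)+D^{2/3}\leq(3\delta/p_0)D'$, because $D'\geq D/N=\Omega(D^{3/4})$. Theorem~\ref{PStheorem} gives $\chi'(H_{s,j})\leq(1+\eta)D'$. Using separate colours for the $N$ parts, and noting that $ND^{2/3}=o(D)$, we conclude from (\ref{EtaChoice}) that
$$\chi'(H)\leq(1+\eta)ND'\leq(c+\epsilon)D.\qedhere$$
\end{proof}

It remains to split an arbitrary hypergraph into separated pieces. We enlarge the auxiliary graph repeatedly, each time joining the pairs which violate separation. The blocks of any one edge can merge only $k-1$ times, so each edge is separated at nearly every stage.

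\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
Choose $\eta>0$ with $(c+\eta)(1+\eta)<c+\epsilon$, and an integer $p>k$ with $p/(p-k)\leq1+\eta$. Set $\Delta_1=0$. For $i=1,\dots,p$, let $r_i$ and $\delta_i$ be given by Lemma~\ref{SeparatedLemma} for $k,t,\Delta_i$ and $\eta$, where we take $r_i$ to be an integer. Then set
$$\Delta_{i+1}=\big\lceil(\Delta_i+1)^{r_i}+kp/\delta_i\big\rceil.$$
Let $\delta=\min_i\delta_i/p$, and let $D$ be large in terms of these constants.

Given $H$ as in the theorem, let $G_1$ be the graph on $V(H)$ with no edges. Join two vertices in $G_{i+1}$ if their distance in $G_i$ is at most $r_i$, or if their codegree in $H$ exceeds $\delta_iD/p$. The codegrees of the pairs containing a given vertex sum to at most $kD$. By induction, $G_i$ has maximum degree at most $\Delta_i$. Also $G_i\subseteq G_{i+1}$.

Say that an edge $e$ is \emph{stable at $i$} if $G_i[e]$ and $G_{i+1}[e]$ have the same components. Whenever $e$ is not stable its number of components drops, so it is stable at more than $p-k$ values $i\in[p]$. Let $\pi_e$ be uniform on these values. Lemma~\ref{SplitLemma} partitions $H$ into $H_1,\dots,H_p$, where every edge of $H_i$ is stable at $i$, and $H_i$ has maximum degree at most
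$$D':=\frac D{p-k}+D^{2/3}\geq\frac Dp.$$

Two vertices in different $G_i$-blocks of an edge of $H_i$ are non-adjacent in $G_{i+1}$. Hence $H_i$ is $(r_i,\delta_iD')$-separated by $G_i$. Every set of $t+1$ vertices has codegree at most $\delta D\leq\delta_iD'$. Lemma~\ref{SeparatedLemma} gives $\chi'(H_i)\leq(c+\eta)D'$, and so
$$\chi'(H)\leq p(c+\eta)D'\leq(c+\epsilon)D.\qedhere$$
\end{proof}

\section{Partite hypergraphs}\label{SectionPartite}
To prove Theorem~\ref{PartiteTheorem} we need only a better peeling lemma. In this section $t\geq2$, and removability is defined with $c=t-1$. Peeling can now get stuck on a $t$-regular hypergraph. We get it moving again by discarding a few random edges.

\begin{lemma}\label{PartitePeel}
For all $t\geq2$, $B$ and $0<\gamma<1$ there are $K_1,K_2,K'$ such that the following holds. Let $S$ be $t$-partite with maximum degree at most $B$, and let $z$ be a fractional matching of $S$. Perform $K_1$ rounds of peeling, discard each remaining edge independently with probability $\gamma$, and perform $K_2$ more rounds. Then the expected number of edges which are not peeled, including the discarded ones, is at most $3\gamma|S|+K'\nu(S)$.
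\end{lemma}
\begin{proof}
Choose an integer $r$ with $(1-\gamma)^r\leq\gamma$. Set
$$\Gamma=B(tB+1)^r,\qquad K_1=\lceil t^2\Gamma/\gamma\rceil,\qquad K_2=t(r+1),\qquad K'=t\Gamma+r.$$
Write $\nu=\nu(S)$. Call a vertex \emph{light} if its current degree is between $1$ and $t-1$, and \emph{heavy} if it exceeds $t$. If $e$ has the largest weight at a light vertex, then the edges meeting $e$ have total weight at most $(t-1)z_e+(t-1)(1-z_e)=t-1$. So a light vertex loses an edge in every round, and becomes isolated within $t-1$ rounds.

In one of the first $K_1$ rounds at most $|S|/K_1$ edges are peeled. The set $S'$ at the start of that round has $u\leq t|S|/K_1$ light vertices. If it has $u'$ heavy vertices, then counting incidences gives
$$t|S'|\geq t(|S'|-\nu-u)+u'.$$
Hence $u'\leq t\nu+t^2|S|/K_1$. This also bounds the number of heavy vertices in the set $S''$ left after $K_1$ rounds.

From now on, distances and components refer to $S''$. Call an edge \emph{exceptional} if it is within distance $r$ of an edge containing a heavy vertex of $S''$. There are at most $\Gamma u'\leq t\Gamma\nu+\gamma|S|$ exceptional edges.

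Let $e\in S''$ be non-exceptional. Suppose that some edge $f$ within distance $r$ of $e$ is discarded, or contains a light vertex of $S''$. Then $f$ is gone within $t-1$ rounds. Along a shortest path from $f$ to $e$, consecutive edges share a vertex of degree at most $t$. Once one of the two edges is gone this vertex is light or isolated, so the next edge is gone within $t-1$ further rounds. Thus $e$ is gone within $K_2$ rounds.

If the component of $e$ has more than $r$ edges, then at least $r$ edges lie within distance $r$ of $e$. So $e$ survives with probability at most $(1-\gamma)^r\leq\gamma$. If the component has at most $r$ edges, then $e$ can survive only if the component is $t$-regular.

The incidence matrix of a $t$-regular component has a non-trivial kernel. Indeed, if some edge has fewer than $t$ vertices, then there are more edges than vertices. Otherwise the matrix is square, and the rows from any two of the $t$ classes have the same sum. So there are at most $\nu$ such components, and those with at most $r$ edges contain at most $r\nu$ edges in all.

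The expected number of discarded edges is at most $\gamma|S|$. Adding the four contributions gives $3\gamma|S|+(t\Gamma+r)\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PartiteTheorem}]
Take $t=k$ and $c=k-1$. We check that the earlier proofs apply to $k$-partite hypergraphs with this value of $c$.

In Lemma~\ref{AverageLemma}, replace the peeling by the procedure of Lemma~\ref{PartitePeel}, with $K=K_1+K_2$. The decision to discard an edge is an additional independent part of its label. This procedure acts separately on components, has the same locality, and satisfies (\ref{PeelBound}). Each peeled edge is still removable from a set containing all edges peeled in the same or a later round. The rest of that proof uses nothing about $c$ except $c\geq1$.

The same is true of the proofs of Lemmas~\ref{EveryEdgeLemma} and~\ref{SeparatedLemma} and Theorem~\ref{MainTheorem}. They apply Lemma~\ref{AverageLemma} only to hypergraphs of blocks, which are $k$-partite when $H$ is. The hypothesis on sets of $t+1$ vertices is vacuous, since $t=k$. Hence $\chi'(H)\leq(k-1+\epsilon)D$.
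\end{proof}

\section{Concluding remarks}\label{SectionConclusion}
We finish with three things which our argument does not provide.

\subsection*{List colouring}
Kahn \cite{Kahn} extended Theorem~\ref{PStheorem} to list colouring, and it is natural to ask the same of Theorem~\ref{MainTheorem}. Our proof divides the colours globally among the $p$ auxiliary graphs and the $q$ local matchings. Arbitrary lists need not be divided evenly by any such partition. A first step would be to decide whether Lemma~\ref{EveryEdgeLemma} holds with $q=1$.

\subsection*{The fractional chromatic index}
A stronger conjecture of Kahn (see \cite{Survey}) asserts that, for $k$-bounded hypergraphs, the chromatic index is asymptotic to the fractional chromatic index. We do not settle this. Our method needs matchings which can be found by short switchings, and we have no reason to think that the matchings in an optimal fractional colouring are of this kind.

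\subsection*{The size of $D_0$}
The recursion for $\Delta_i$ makes $D_0$ extremely large, and the resulting $o(D)$ error terms decay very slowly. It would be interesting to know whether the error in Conjecture~\ref{AKconj} can be taken to be $D^{1-\alpha}$ for some $\alpha=\alpha(k)>0$.

\begin{thebibliography}{99}

\bibitem{AK}
N.~Alon and J.~H. Kim.
On the degree, size, and chromatic index of a uniform hypergraph.
\emph{J. Combin. Theory Ser. A}, 77:165--170, 1997.

\bibitem{AS}
N.~Alon and J.~H. Spencer.
\emph{The Probabilistic Method}.
Wiley, fourth edition, 2016.

\bibitem{Arndt}
S.~Arndt, B.~Moseley, K.~Pruhs, C.~Swamy, and M.~Zlatin.
Approximation algorithms for matroid-intersection coloring with applications to Rota's basis conjecture.
arXiv:2604.03735, 2026.

\bibitem{Baker}
B.~S. Baker.
Approximation algorithms for NP-complete problems on planar graphs.
\emph{J. ACM}, 41:153--180, 1994.

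\bibitem{Bansal}
N.~Bansal.
Constructive algorithms for discrepancy minimization.
In \emph{Proceedings of FOCS}, pages 3--10, 2010.

\bibitem{CCHMP}
D.~Chakraborti, M.~Christoph, Z.~Hunter, R.~Montgomery, and T.~Petrov.
Almost-full transversals in equi-$n$-squares.
Preprint, 2024.

\bibitem{CL}
Y.~H. Chan and L.~C. Lau.
On linear and semidefinite programming relaxations for hypergraph matching.
\emph{Math. Program.}, 135:123--148, 2012.

\bibitem{Furedi}
Z.~F\"uredi.
Maximum degree and fractional matchings in uniform hypergraphs.
\emph{Combinatorica}, 1:155--162, 1981.

\bibitem{FKS}
Z.~F\"uredi, J.~Kahn, and P.~D. Seymour.
On the fractional matching polytope of a hypergraph.
\emph{Combinatorica}, 13:167--180, 1993.

\bibitem{Kahn}
J.~Kahn.
Asymptotically good list-colorings.
\emph{J. Combin. Theory Ser. A}, 73:1--59, 1996.

\bibitem{Survey}
D.~Y. Kang, T.~Kelly, D.~K\"uhn, A.~Methuku, and D.~Osthus.
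Graph and hypergraph colouring via nibble methods: a survey.
In \emph{Proceedings of the 8th European Congress of Mathematics}. EMS Press, 2023.

\bibitem{LM}
S.~Lovett and R.~Meka.
Constructive discrepancy minimization by walking on the edges.
\emph{SIAM J. Comput.}, 44:1573--1582, 2015.

\bibitem{PP}
O.~Parekh and D.~Pritchard.
Generalized hypergraph matching via iterated packing and local ratio.
In \emph{Approximation and Online Algorithms (WAOA 2014)}. Springer, 2015.

\bibitem{PS}
N.~Pippenger and J.~Spencer.
Asymptotic behavior of the chromatic index for hypergraphs.
\emph{J. Combin. Theory Ser. A}, 51:24--42, 1989.

\bibitem{Pok}
A.~Pokrovskiy.
Rainbow matchings and rainbow connectedness.
arXiv:1504.05373, 2015.

\bibitem{Shannon}
C.~E. Shannon.
A theorem on coloring the lines of a network.
\emph{J. Math. Physics}, 28:148--151, 1949.

\end{thebibliography}

\end{document}
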